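\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand\PHI{\boldsymbol{\Phi}}
\newcommand\PSI{\boldsymbol{\Psi}}
\newcommand\pr{\mathbb P}
\newcommand\Erw{\mathbb E}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\suc{\mathrm{success}}
\newcommand\var{\mathrm{var}}
\newcommand\Bin{\mathrm{Bin}}
\newcommand\eps{\varepsilon}
\newcommand\whp{w.h.p.}

\begin{document}

\title{Clause learning with imperfect decisions needs exponential time on satisfiable random formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Modern complete SAT solvers combine backtracking with clause learning and restarts. Resolution lower bounds show that they are slow on unsatisfiable random formulas, but do not by themselves apply to satisfiable ones. We prove exponential lower bounds on satisfiable random $k$-SAT formulas that allow arbitrary, even computationally unbounded, rules for choosing variables, learning clauses and restarting. What we assume is that the solver lacks full control over the signs of its decisions. If each decision gets a random sign with a fixed positive probability, the solver needs time $\exp(\Omega(n))$ once the clause/variable density exceeds $C2^k\ln k/k$. This is within a constant factor of the density where the solution space shatters. If the signs are fixed in advance, the same holds above $C2^k\ln^2k/k$, with no randomness in the solver. Finally, for every $k\geq3$, solvers that occasionally branch on a random literal, and that either backtrack chronologically or restart frequently, need exponential time on a whole interval of densities below the satisfiability threshold.
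\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Background and motivation}
Let $\PHI=\PHI_k(n,m)$ be a random $k$-CNF with $m$ clauses, whose $km$ literals are drawn independently and uniformly from the $2n$ literals over $V=\{x_1,\ldots,x_n\}$. These formulas became a standard benchmark when experiments showed that backtracking solvers struggle near the density $m/n=r_k$ at which satisfiability is lost~\cite{CKT,MSL}. The threshold $r_k$ is now known to exist for every $k\geq3$~\cite{Carenini}, and $r_k=2^k\ln2-O(1)$ for large $k$~\cite{DSS}.

The computational side is less well understood. The set of satisfying assignments shatters into small clusters at density about $2^k\ln k/k$~\cite{AC}, and the algorithm {\tt Fix} finds satisfying assignments up to about the same density~\cite{Fix}. Coja-Oghlan, Haqshenas and Hetterich~\cite{CHH} sought rigorous evidence that algorithms used in practice break down in this range. They supplied it for {\tt Walksat}, which they showed to need exponential time for $m/n\geq c2^k\ln^2k/k$.

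The dominant method in practice, however, is conflict-driven clause learning (CDCL)~\cite{GRASP,Chaff,MiniSat}. A CDCL solver assigns variables one at a time and propagates the consequences. It learns a new clause from each conflict, jumps back, and restarts now and then while keeping what it has learnt. On an unsatisfiable formula its run yields a resolution refutation, so it needs exponential time on random formulas of any fixed density above $r_k$~\cite{CS}. Experiments indicate that the exponential behaviour begins below $r_k$~\cite{Coarfa}. But on a satisfiable formula nothing has to be refuted, and a perfect heuristic would simply write down a solution. Indeed, a lower bound for all polynomial-time heuristics would imply $\mathrm P\neq\mathrm{NP}$~\cite{AHI}. The known lower bounds on satisfiable random formulas concern a few simple branching rules without learning or restarts~\cite{ABM,AMM}. We are not aware of any superpolynomial lower bound on these formulas for a solver that both learns and restarts.

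We prove such bounds. We make no attempt to analyse a particular heuristic. Instead we show that above a certain density no heuristic, however powerful, can compensate for a small rate of random decisions.

\subsection{The main results}
We identify a partial assignment with the set of literals that it makes true. Fix a formula $\Phi$ and a budget $\omega$. For a partial assignment $\pi$ and an unassigned literal $l$ we write $\pi\vdash l$ if resolution derives from $\Phi$, in at most $\omega$ steps, a clause all of whose literals other than $l$ are false under $\pi$.

A {\em trail} is a sequence of literals on distinct variables. Each literal is marked as a {\em decision} or as {\em inferred}, and each inferred literal $l$ satisfies $\tau\vdash l$, where $\tau$ is the part of the trail before $l$. A {\em solver} starts from the empty trail and makes the moves shown in Figure~\ref{fig}. It selects its moves by an arbitrary randomised rule, which may depend on all of $\Phi$ and on the whole history and need not be efficiently computable. Let $\suc(\cS,\Phi,\omega)$ be the probability that within $\omega$ moves the trail of the solver $\cS$ becomes a complete satisfying assignment.

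\begin{figure}[h]
\begin{tabular}{lp{11.5cm}}
{\tt Decide} & Append an unassigned literal as a decision.\\
{\tt Infer} & If the trail is $\tau$ and $\tau\vdash l$, append $l$ as an inferred literal.\\
{\tt Backjump} & Pick a decision on the trail and let $\tau$ be the part before it. If $\tau\vdash l$, replace the trail by $\tau$ followed by the inferred literal $l$.\\
{\tt Restart} & Replace the trail by the empty trail.
\end{tabular}
\caption{The moves of a solver.}\label{fig}
\end{figure}

Learnt clauses are derived by resolution. Hence a run of DPLL or CDCL that takes time $T$ is a run in this model with a budget polynomial in $T$ and $n$. This holds for every learning scheme, clause deletion policy and restart schedule.

Let $0<p\leq1/2$. A solver is {\em $p$-noisy} if, whenever it decides, for every $\sigma\in\{0,1\}^V$ the new literal is false under $\sigma$ with probability at least $p$, given the past. For example, take any heuristic and with probability $2p$ replace the sign that it proposes by a coin flip. Or with probability $2p$ branch on a uniformly random unassigned literal.

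\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ with the following property. For all $k\geq3$ and $0<p\leq1/2$ there is $\gamma>0$ such that if $m/n\geq cp^{-5}2^k\ln k/k$, then \whp\ every $p$-noisy solver $\cS$ satisfies
$$\suc(\cS,\PHI,\lceil\exp(\gamma n)\rceil)\leq\exp(-\gamma n).$$
\end{theorem}

For fixed $p$ the density is within a constant factor of the shattering threshold, and lower than $r_k$ by a factor of order $k/\ln k$. It cannot be reduced by more than a factor $O(\ln k)$, because random decisions with unit propagation succeed with probability bounded away from zero for $m/n<c'2^k/k$~\cite{CF}.

Like the theorem of~\cite{CHH}, Theorem~\ref{thm1} has content only for large $k$. Our second result applies to every clause length, including $k=3$. Call a solver {\em $p$-exploring} if, whenever it decides, each unassigned literal is chosen with probability at least $p/(2n)$, given the past. Branching on a random literal with probability $p$ achieves this. A backjump that replaces the decision $l'$ following $\tau$ is {\em forced} if $\tau\vdash\neg l'$, and {\em voluntary} otherwise.

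\begin{theorem}\label{thm2}
For all $k\geq3$ and $0<p\leq1$ there are $\eps,\gamma>0$ such that if $m/n\geq r_k-\eps$, then \whp\ the following holds. Every $p$-exploring solver $\cS$ that never makes more than $\gamma n$ voluntary backjumps without restarting satisfies
$$\suc(\cS,\PHI,\lceil\exp(\gamma n)\rceil)\leq\exp(-\gamma n).$$
\end{theorem}

The condition on backjumps holds for DPLL and for clause learning with chronological backtracking, under any restart policy, since all their backjumps are forced. It also holds for CDCL with arbitrary backjumping if the solver restarts at least once every $\gamma n$ conflicts. For all these solvers, if they explore, random $3$-SAT is exponentially hard on an interval of satisfiable densities.

The third result needs no randomness in the solver.

\begin{theorem}\label{thm3}
There is an absolute constant $c>0$, and for each $k\geq3$ there is $\gamma>0$, with the following property. Let $m/n\geq c2^k\ln^2k/k$, and let $\Sigma$ be a set of at most $\exp(n/k)$ assignments chosen independently of $\PHI$. Then \whp\ there is no trail with budget $\lceil\exp(\gamma n)\rceil$ that is a complete satisfying assignment of $\PHI$ and whose decisions all agree with a single member of $\Sigma$.
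\end{theorem}

Thus a solver that always sets decision variables to false, as early versions of MiniSat~\cite{MiniSat} did, needs exponential time whatever variables it picks. The same is true if it draws a new sign vector at each restart, independently of the formula.

We have not optimised constants. Our theorems do not cover phase saving without noise, partial restarts, or inference rules that resolution does not simulate. We also leave open whether the factor $\ln k$ in Theorem~\ref{thm1} is necessary.

\subsection{Related work}
Achlioptas, Beame and Molloy~\cite{ABM} proved exponential lower bounds for DPLL with certain simple heuristics at densities of order $2^k/k$. Achlioptas and Menchaca-Mendez~\cite{AMM} obtained such bounds for satisfiable random $3$-CNFs. These proofs follow the first descent of the algorithm until it reaches a residual formula that is hard to refute. For those heuristics the density in~\cite{ABM} is lower than ours. But the method relies on the unexplored part of the formula being random, and that fails once a solver has read the input or restarted many times.

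Alekhnovich, Hirsch and Itsykson~\cite{AHI} introduced {\em drunk} DPLL algorithms, which choose variables arbitrarily and signs uniformly at random. They constructed satisfiable formulas that are hard for these algorithms. Drunk solvers are $1/2$-noisy. Li, Fleming, Vinyals, Pitassi and Ganesh~\cite{LFVPG} showed that restarts can make drunk clause-learning solvers exponentially faster on satisfiable formulas. So lower bounds without restarts do not transfer automatically.

A separate line of work uses forbidden configurations of solutions to rule out algorithms whose output depends stably on the input. It includes the results of Rahman and Vir\'ag~\cite{RV} and of Gamarnik and Sudan~\cite{GS} on local algorithms. Bresler and Huang~\cite{BH} showed that low-degree polynomials fail on random $k$-SAT above about $4.911\cdot2^k\ln k/k$; see also~\cite{HS25}. The solvers that we consider need not be stable in any sense.

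We borrow several ideas. From~\cite{CHH} we take the plan of isolating quasirandom properties, the notion of a {\em mist}, and the idea of showing that the algorithm is repelled from each point of the mist. Our condition {\bf Q2} below is a variant of theirs, which in turn goes back to~\cite{GS,RV}. Forbidden trees were introduced by Huang and Sellke~\cite{HS22} for spin glasses. Lemma~\ref{lem_width} is the width argument of Ben-Sasson and Wigderson~\cite{BSW}. Closure operators that restore expansion are a standard tool in proof complexity; see, e.g.,~\cite{AHI}.

\subsection{Notation and preliminaries}
Asymptotics refer to $n\to\infty$ with $k$ and $p$ fixed, and we omit rounding where it is immaterial. Put $\rho=2^{-k}m/n$. If $\rho>1$, then the expected number of satisfying assignments is at most $(2/e)^n$ and the theorems are trivial. So we assume $\rho\leq1$ throughout.

We write $\var(l)$ for the variable of a literal $l$. We write $V(\pi)$ for the variables assigned by $\pi$, and $V(I)$ for the variables occurring in a set $I$ of clauses. Clauses are distinguished by their indices, and each has $k$ {\em slots} that hold its literals. Let $\neg\pi$ be the set of literals that are false under $\pi$. The {\em distance} $d(\pi,\pi')=|\pi\cap\neg\pi'|$ is the number of variables to which $\pi,\pi'$ give opposite values. For a set $B$ of literals, $N(B)$ is the number of clauses in which all but at most three slots hold literals from $B$.

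Besides the Chernoff bound and the bounded differences inequality we use two results from the literature. The second is needed only for Theorem~\ref{thm2}.

\begin{theorem}[\cite{BSW}]\label{thm_bsw}
If a CNF on $n$ variables with clauses of length at most $k$ has a resolution refutation of size $S$, then it has one in which all clauses have length at most $k+O(\sqrt{n\ln S})$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{Panchenko}}]\label{thm_energy}
For every $k\geq3$ there is $r_k>0$ such that for the random formula with $\mathrm{Po}(rn)$ clauses the following holds. If $r<r_k$, it is satisfiable \whp\ If $r>r_k$, there is $\eta>0$ such that \whp\ every assignment violates at least $\eta n$ clauses.
\end{theorem}

The proof in~\cite{Panchenko} builds on work of Carenini~\cite{Carenini} and on a deletion argument that it credits to OpenAI. By monotonicity the theorem also holds with $\lceil rn\rceil$ clauses. Changing one clause changes the minimum number of violated clauses by at most one. Hence the bounded differences inequality shows that for every $r>r_k$ there are $\eta,\zeta>0$ such that for $m\geq rn$ and large $n$,
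\begin{equation}\label{eq_energy}
\pr[\text{some assignment violates at most $\eta n$ clauses of }\PHI_k(n,m)]\leq\exp(-\zeta n).
\end{equation}

\section{Outline}\label{sec_outline}

Think of a solver that knows all satisfying assignments. It can aim for one of them, but noise will soon push it off course, so it must keep changing its target. We divide the trail into stages, each of which reduces the number of unassigned variables by a factor $L$. Suppose that at the start of a stage all useful outcomes lie near one of a bounded number of points. Then the solver is exponentially unlikely to reach any of them. The probability is so small that we can afford a union bound over all moments of the run, and this disposes of restarts.

The difficulty is that inferred literals are not subject to noise. Worse, every inferred literal can be used in a backjump to undo one unwelcome decision. So we must show that inferences are rare. We will see that many inferences require many nearly falsified clauses. But late in the trail there do exist partial assignments with many such clauses, and the solver knows where they are.

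Our answer is that it cannot reach them. To steer towards such an assignment in spite of the noise, the solver needs $L$ well separated options in every earlier stage. These options form a tree, and we show that a random formula contains no such tree.

To make this precise, let
$$L=\lceil8/p\rceil\geq16,\qquad K=32L^4\ln k,\qquad n_j=n/L^j,\qquad k_j=k/L^j .$$
In Theorem~\ref{thm1} we take $c=32\cdot9^5$. Since $L\leq9/p$, this gives $k\geq\rho k\geq LK$. Let $J\geq1$ be the largest integer with $k_J\geq K$. Then
\begin{equation}\label{eq_par}
K\leq k_J<LK\leq\rho k,\qquad J\leq\ln k/\ln16,\qquad LJ\leq k .
\end{equation}
Let $\cP_j$ be the set of partial assignments that leave exactly $n_j$ variables unassigned. The {\em children} of $\pi\in\cP_j$ are its extensions in $\cP_{j+1}$.

For $0\leq h\leq J$ call $\pi\in\cP_h$ {\em rich} if there is a set $B$ of literals such that
\begin{equation}\label{eq_rich}
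\neg\pi\subset B,\qquad B\cap\pi=\emptyset,\qquad|B|\leq n-n_{h+1}/2,\qquad N(B)\geq n_{h+2}/4 .
\end{equation}
We define the {\em $h$-fertile} partial assignments by downward induction. An element of $\cP_h$ is $h$-fertile if it is rich. For $j<h$, an element of $\cP_j$ is $h$-fertile if it has $L$ children that are $h$-fertile and have pairwise distance at least $n_{j+1}$.

Let $\delta=\delta(k)\in(0,1/(2k)]$ be the constant from Lemma~\ref{lem_Q1} below. A formula is {\em quasirandom} if it has the following three properties.
\begin{description}
\item[Q1] Every set $I$ of at most $\delta n$ clauses satisfies $|V(I)|\geq(k-17/16)|I|$.
\item[Q2] No $\pi\in\cP_J$ extends to $k$ satisfying assignments of pairwise distance at least $n_{J+1}$.
\item[Q3] For no $0\leq h\leq J$ is the empty assignment $h$-fertile.
\end{description}

\begin{proposition}\label{prop_solver}
There is $\gamma=\gamma(k,p)>0$ such that for large $n$, every quasirandom $\Phi$ and every $p$-noisy solver $\cS$ we have $\suc(\cS,\Phi,\lceil\exp(\gamma n)\rceil)\leq\exp(-\gamma n)$.
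\end{proposition}

\begin{proposition}\label{prop_quasi}
If $\rho k\geq LK$, then $\PHI$ is quasirandom \whp
\end{proposition}

Together these give Theorem~\ref{thm1}. They are proved in Sections~\ref{sec_solver} and~\ref{sec_quasi}.

For small $k$ first moment estimates of this kind are too weak, and Theorem~\ref{thm2} needs another idea. We show that a successful solver would prove too much. The random literals that it tolerates can be taken from additional random clauses, of whose existence the solver is unaware. It would then satisfy almost all clauses of a formula of density greater than $r_k$, contrary to~\eqref{eq_energy}. The details are in Section~\ref{sec_thm2}. Theorem~\ref{thm3} follows quickly from our bound on inferences and is proved in Section~\ref{sec_thm3}.

\section{Proof of Proposition~\ref{prop_solver}}\label{sec_solver}

The first two lemmas use only {\bf Q1} and hold for every $k\geq3$. For a set $H$ of variables and a set $I$ of clauses, let $\partial_H(I)$ be the number of variables outside $H$ that occur in exactly one clause of $I$.

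\begin{lemma}\label{lem_width}
There is $\gamma_0=\gamma_0(k)>0$ such that the following holds for large $n$ and $\omega\leq\lceil\exp(\gamma_0n)\rceil$. Let $\sigma$ be a satisfying assignment and let $\sigma_H$ be its restriction to $H\subset V$. Suppose that every non-empty set $I$ of at most $\delta n/2$ clauses not satisfied by $\sigma_H$ has $\partial_H(I)\geq1+|I|/4$. If $\tau\subset\sigma_H$ and $\tau\vdash l$, then $\var(l)\in H$.
\end{lemma}
\begin{proof}
Suppose that $\var(l)\notin H$. Then $\sigma_H\cup\{\neg l\}$ falsifies a clause that can be derived in $\omega$ steps. Hence the restriction $\Phi'$ of $\Phi$ by this partial assignment has a refutation of size $O(\omega)$. In every set $I$ of at most $\delta n/2$ clauses of $\Phi'$, at least $|I|/4$ variables occur in exactly one clause.

Consider any refutation of $\Phi'$. For a clause $D$ in it, let $I(D)$ be a smallest set of clauses of $\Phi'$ that implies $D$. If a variable $x$ occurs in exactly one clause $C\in I(D)$, then $x$ occurs in $D$. Indeed, some assignment satisfies $I(D)\setminus\{C\}$ and violates $D$. It must violate $C$, and flipping $x$ makes it satisfy $I(D)$ and therefore $D$.

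It follows that $|I(D)|>\delta n/2$ for the empty clause. Moreover, $|I(D)|\leq1$ for the clauses of $\Phi'$, and $|I(\cdot)|$ is subadditive under resolution. So some $D$ has $\delta n/4<|I(D)|\leq\delta n/2$, and this clause has length at least $\delta n/16$. For small $\gamma_0$ this contradicts Theorem~\ref{thm_bsw}.
\end{proof}

From now on $\gamma\leq\gamma_0$ and $\omega=\lceil\exp(\gamma n)\rceil$. The next lemma converts inferences into nearly falsified clauses.

\begin{lemma}\label{lem_closure}
Assume {\bf Q1}. Let $\pi\subset\pi'$ be initial segments of a trail that is a satisfying assignment $\sigma$. Suppose that more than $u\geq12$ literals of $\pi'\setminus\pi$ are inferred. Then there is a set $B$ of literals with
$$\neg\pi\subset B,\qquad B\cap\pi=\emptyset,\qquad|B|\leq|\pi'|+2u,\qquad N(B)\geq u/4 .$$
\end{lemma}
\begin{proof}
For $U\subset V$ let $B(U)$ consist of $\neg\pi'$ and both literals of every variable in $U$. Start from $U=\emptyset$. As long as some clause not satisfied by $\pi$ has between one and three slots outside $B(U)$, add the variables of these slots to $U$. These variables are unassigned by $\pi$. The clause then lies entirely in $B(U)$ and is never used again. If $\lfloor u/3\rfloor\geq u/4$ steps can be made, stop there; then $B=B(U)$ is as required.

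Otherwise the process ends with $|U|\leq u$, and every clause not satisfied by $\pi$ has either no slots or at least four slots outside $B(U)$. Let $l\in\pi'\setminus\pi$ be inferred, let $\tau$ be the part of the trail before $l$, and put $H=V(\tau)\cup U$.

Consider a clause that is not satisfied by $\sigma_H$. It contains a literal that is true under $\sigma$ and whose variable is outside $H$. This literal is not in $B(U)$, so the clause has at least four slots outside $B(U)$. The variable of such a slot is not in $U$. Nor is it in $V(\tau)$, since its literal would then either belong to $\neg\pi'$ or satisfy the clause under $\sigma_H$. Thus the clause has at least four slots with variables outside $H$.

Now let $I$ be a non-empty set of at most $\delta n/2$ such clauses. By {\bf Q1}, at most $2(k|I|-|V(I)|)\leq17|I|/8$ of their slots hold a variable that occurs in another slot of $I$. Hence $\partial_H(I)\geq15|I|/8\geq1+|I|/4$. Lemma~\ref{lem_width} gives $\var(l)\in H$, and therefore $\var(l)\in U$. So at most $u$ literals of $\pi'\setminus\pi$ are inferred, a contradiction.
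\end{proof}

To deal with backjumps we use the following immediate consequence of the rules in Figure~\ref{fig}.

\begin{fact}\label{fact}
Suppose that the trail equals $\tau$ at some time, and that in the period that follows there is no restart and no literal of $\tau$ is removed. Then the first move of this period puts a literal into the position after $\tau$. If this literal is inferred, it stays throughout the period. If it is a decision, it either stays or is replaced by an inferred literal, which then stays.
\end{fact}

\begin{lemma}\label{lem_repel}
Let $\cS$ be $p$-noisy. Condition on its history up to a time $t$ at which the trail is some $\pi\in\cP_j$, where $j\leq J$, and fix $\mu\in\{0,1\}^V$. Consider the event that, with no restart and no removal of a literal of $\pi$, the solver reaches a trail $\pi'\in\cP_{j+1}$ such that $\pi'\setminus\pi$ contains at most $n_{j+2}$ inferred literals and fewer than $2n_{j+1}$ literals that are false under $\mu$. This event has probability at most $\exp(-pn_j/10)$.
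\end{lemma}
\begin{proof}
Number the positions after $\pi$ by $1,\ldots,n_j-n_{j+1}$, and fix a set $G$ of at most $n_{j+2}$ of them. Put $t_0=t$ and $\tau_0=\pi$. Let $t_i$ be the first time after $t_{i-1}$ at which the trail consists of $\tau_{i-1}$ and one further literal, which is inferred if $i\in G$ and a decision if $i\notin G$. Let $\tau_i$ be the trail at that time. We put $t_i=\infty$ if there is no such time, or if a restart or the removal of a literal of $\tau_{i-1}$ comes first.

The $t_i$ are stopping times. By Fact~\ref{fact}, if the event occurs and $G$ is the set of positions of the inferred literals in $\pi'\setminus\pi$, then all $t_i$ are finite and the $\tau_i$ are initial segments of $\pi'$.

For $i\notin G$ let $Y_i=0$ if $t_i<\infty$ and the last literal of $\tau_i$ is true under $\mu$, and let $Y_i=1$ otherwise. By Fact~\ref{fact}, $Y_i$ is determined by the move that follows time $t_{i-1}$. Since $\cS$ is $p$-noisy, $Y_i=1$ with probability at least $p$ given the history up to $t_{i-1}$. At least $3n_j/4$ positions lie outside $G$, so $\sum_iY_i$ stochastically dominates $\Bin(3n_j/4,p)$. As $2n_{j+1}\leq pn_j/4$, the Chernoff bound gives
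$$\pr\Big[\sum_{i\notin G}Y_i<2n_{j+1}\Big]\leq\exp(-pn_j/6).$$
The number of choices of $G$ is at most $(eL^2)^{n_j/L^2}\leq\exp(n_j/(2L))\leq\exp(pn_j/16)$, because $L\geq16$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_solver}]
For $j\leq J$ call $\pi\in\cP_j$ {\em barren} if it is not $h$-fertile for any $j\leq h\leq J$. To each barren $\pi$ we attach a {\em mist} $\cM(\pi)$ of at most $k$ partial assignments.

If $j<J$, choose for each $j<h\leq J$ a maximal family of $h$-fertile children of $\pi$ with pairwise distance at least $n_{j+1}$. Each family has fewer than $L$ members, because $\pi$ is barren. Let $\cM(\pi)$ be their union, which has size at most $LJ\leq k$. If $j=J$, let $\cM(\pi)$ be a maximal family of satisfying extensions of $\pi$ with pairwise distance at least $n_{J+1}$. It has fewer than $k$ members by {\bf Q2}. In both cases, fix for each $\mu\in\cM(\pi)$ an extension $\bar\mu\in\{0,1\}^V$. This assigns at most $n_{j+1}$ further variables.

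Suppose that the solver succeeds, and let $\pi_i\in\cP_i$ for $0\leq i\leq J+1$ be the initial segments of its final trail. By {\bf Q3}, $\pi_0$ is barren. Let $j\leq J$ be the largest index such that $\pi_j$ is barren.

Since $\pi_j$ is not rich, Lemma~\ref{lem_closure} with $u=n_{j+2}$ shows that $\pi_{j+1}\setminus\pi_j$ contains at most $n_{j+2}$ inferred literals. Here we use $|\pi_{j+1}|+2n_{j+2}\leq n-n_{j+1}/2$. Moreover, either $j<J$ and $\pi_{j+1}$ is $h$-fertile for some $h$, or $j=J$ and $\pi_{j+1}$ extends to a satisfying assignment. By maximality, some $\mu\in\cM(\pi_j)$ has $d(\pi_{j+1},\mu)<n_{j+1}$. Hence $d(\pi_{j+1},\bar\mu)<2n_{j+1}$.

Let $t\leq\omega$ be the last time at which the trail equals $\pi_j$. After time $t$ there is no restart and no literal of $\pi_j$ is removed. So the event of Lemma~\ref{lem_repel} occurs for $t$ and $\bar\mu$. The trail at time $t$ determines $j$ and the mist, and $n_j\geq n/k$. A union bound over $t$ and over the members of the mist gives
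$$\suc(\cS,\Phi,\omega)\leq(\omega+1)\,k\exp(-pn/(10k)).$$
Thus $\gamma=\min\{\gamma_0,p/(30k)\}$ will do.
\end{proof}

\section{Proof of Proposition~\ref{prop_quasi}}\label{sec_quasi}

We verify the three conditions in turn.

\begin{lemma}\label{lem_Q1}
For every $k\geq3$ there is $0<\delta\leq1/(2k)$ such that $\PHI$ satisfies {\bf Q1} \whp\ whenever $\rho\leq1$.
\end{lemma}
\begin{proof}
Expose the $ks$ slots of $s$ given clauses one by one. Each repeats an earlier variable with probability at most $ks/n$, and {\bf Q1} fails for these clauses only if there are more than $17s/16$ repeats. Since $m\leq2^kn$, the expected number of bad sets of size $s$ is at most
$$\binom ms2^{ks}(ks/n)^{17s/16}\leq\big(e4^kk^{17/16}(s/n)^{1/16}\big)^s .$$
If $\delta$ is small enough, the sum over $1\leq s\leq\delta n$ is $o(1)$.
\end{proof}

\begin{lemma}\label{lem_Q2}
$\PHI$ satisfies {\bf Q2} \whp
\end{lemma}
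\begin{proof}
There are at most $3^n2^{kn_J}=\exp(n(\ln3+k_J\ln2))$ ways to choose $\pi\in\cP_J$ and $k$ complete extensions of $\pi$. Two assignments at distance at least $n_{J+1}$ both violate a random clause with probability at most $2^{-k}\exp(-k_{J+1})$, and $k_{J+1}\geq32L^3\ln k$. So if the $k$ extensions have pairwise distance at least $n_{J+1}$, then a random clause is violated by at least one of them with probability at least
$$k2^{-k}-\binom k22^{-k}\exp(-k_{J+1})\geq0.9\,k2^{-k}.$$
All of them satisfy $\PHI$ with probability at most $\exp(-0.9\rho kn)$. By~\eqref{eq_par} this is at most $\exp(-0.9k_Jn)$, and the union bound applies.
\end{proof}

For {\bf Q3} we need a simple estimate. Let $k\geq12$ and let $B$ be a fixed set of at most $n-s$ literals. The expected number of clauses of $\PHI$ with all but at most six slots in $B$ is at most
\begin{equation}\label{eq_short}
m\binom k6\Big(\frac{n-s}{2n}\Big)^{k-6}\leq(2k)^6\,n\exp\Big(-\frac{ks}{2n}\Big).
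\end{equation}

\begin{lemma}\label{lem_Q3}
$\PHI$ satisfies {\bf Q3} \whp
\end{lemma}
\begin{proof}
Fix $h\leq J$. If the empty assignment is $h$-fertile, there is an $L$-ary tree of partial assignments $\pi_a\in\cP_j$, indexed by $a\in[L]^j$ for $0\leq j\leq h$, with the following properties. The $L$ successors of a node of depth $j<h$ are children of that node with pairwise distance at least $n_{j+1}$. Each leaf $a\in[L]^h$ carries a set $B_a$ that satisfies~\eqref{eq_rich} for $\pi_a$.

We first count the possible trees. Each of the $L^{j+1}$ nodes of depth $j+1$ can be chosen in at most $3^{n_j}$ ways given its parent. Each of the $L^h$ sets $B_a$ can be chosen in at most $4^{n_h}$ ways. By~\eqref{eq_par} the total is at most
\begin{equation}\label{eq_trees}
3^{hLn}4^n\leq\exp(nL\ln k/2).
\end{equation}

Now fix a tree that meets all requirements apart from the lower bounds on $N(B_a)$. For leaves $a,b$ let $j(a,b)$ be the depth of their last common ancestor, with $j(a,a)=h$. We claim that
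\begin{equation}\label{eq_inter}
|B_a\cap B_b|\leq n-n_{j(a,b)+1}/2 .
\end{equation}
For $a=b$ this is part of~\eqref{eq_rich}. For $a\neq b$ the set $\pi_b\cap\neg\pi_a$ has at least $n_{j(a,b)+1}$ elements. They all lie in $B_a\setminus B_b$, and $|B_a|\leq n$.

For a random clause $C$ let $A(C)$ be the set of leaves $a$ such that all but at most three slots of $C$ lie in $B_a$. If $a,b\in A(C)$, then all but at most six slots lie in $B_a\cap B_b$. So~\eqref{eq_short} and~\eqref{eq_inter} give
\begin{equation}\label{eq_pair}
m\,\pr[a,b\in A(C)]\leq(2k)^6\,n\exp(-k_{j(a,b)+1}/4).
\end{equation}

Put $\theta=k_{h+1}/8$. Suppose that $A(C)\neq\emptyset$, and let $j$ be the depth of the last common ancestor of all leaves in $A(C)$. Then $|A(C)|\leq L^{h-j}$, so $\theta|A(C)|\leq k_{j+1}/8$. Moreover, some $a,b\in A(C)$, possibly equal, have $j(a,b)=j$. Therefore, by~\eqref{eq_pair},
$$m\,\Erw\big[e^{\theta|A(C)|}-1\big]\leq\sum_{a,b}m\,\pr[a,b\in A(C)]\,e^{k_{j(a,b)+1}/8}\leq L^{2h}(2k)^6\,n\,e^{-k_{h+1}/8}\leq n,$$
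where we used $L^h\leq k$ and $k_{h+1}\geq32L^3\ln k$.

The clauses are independent, so $\Erw\exp(\theta\sum_aN(B_a))\leq e^n$. If all leaves satisfy~\eqref{eq_rich}, then $\sum_aN(B_a)\geq L^hn_{h+2}/4=n/(4L^2)$. By Markov's inequality this has probability at most
$$\exp\Big(n-\frac{k_hn}{32L^3}\Big)\leq\exp(n-nL\ln k).$$
Together with~\eqref{eq_trees} and a sum over $h$, this proves the lemma.
\end{proof}

Proposition~\ref{prop_quasi} follows from Lemmas~\ref{lem_Q1}--\ref{lem_Q3}.

\section{Proof of Theorem~\ref{thm2}}\label{sec_thm2}

Let $k\geq3$ be arbitrary and let $\Phi$ satisfy {\bf Q1}. We look only at the first $R=\delta n/32$ decisions of a descent. Note that $9kR/n\leq1/4$.

We want to satisfy additional random clauses by feeding their literals to the solver as noise. The danger is that one decision sets off a long chain of inferences that falsifies an additional clause before we can react. We therefore construct a set that contains all variables the solver can infer and that, on average over a parameter, grows only by a bounded amount per decision.

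\subsection{A slowly growing hull}
Let $\Lambda=[k-5/4,k-9/8]$.

\begin{lemma}\label{lem_hull}
To each $A\subset V$ with $|A|\leq R$ and each $\beta\in\Lambda$ we can assign a set $H_\beta(A)\supset A$ of variables such that the following hold.
\begin{description}
\item[H1] $H_\beta(\emptyset)=\emptyset$, and $H_\beta(A)\subset H_\beta(A')$ if $A\subset A'$.
\item[H2] If $A'=A\cup\{x\}$, then the average of $|H_\beta(A')\setminus H_\beta(A)|$ over $\beta\in\Lambda$ is at most $9k$.
\item[H3] If $\tau$ extends to a satisfying assignment, $V(\tau)\subset H_\beta(A)$ and $\tau\vdash l$, then $\var(l)\in H_\beta(A)$.
\end{description}
\end{lemma}
\begin{proof}
For sets $I$ of at most $\delta n$ clauses let
$$g_{A,\beta}(I)=\beta|I|-|V(I)\setminus A|,$$
and let $f_A(\beta)\geq0$ be the maximum of this function. By {\bf Q1} we have $g_{A,\beta}(I)\leq|A|-|I|/16$. So every maximiser has size at most $16|A|\leq\delta n/2$. Since $g_{A,\beta}$ is supermodular, the union of two maximisers is a maximiser. Let $I_\beta(A)$ be the largest maximiser and put $H_\beta(A)=A\cup V(I_\beta(A))$.

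Clearly $I_\beta(\emptyset)=\emptyset$. Let $A\subset A'$, $I=I_\beta(A)$ and $I'=I_\beta(A')$. Since $V(I)\setminus(V(I')\cup A')\subset V(I)\setminus(V(I\cap I')\cup A)$, we have
$$g_{A',\beta}(I\cup I')-g_{A',\beta}(I')\geq g_{A,\beta}(I)-g_{A,\beta}(I\cap I')\geq0 .$$
Hence $I\subset I'$, which proves {\bf H1}.

The function $f_A$ is convex and piecewise linear, and its derivative is $|I_\beta(A)|$ outside a finite set. If $A'=A\cup\{x\}$, then $0\leq f_{A'}-f_A\leq1$. Therefore
$$\int_\Lambda|I_\beta(A')\setminus I_\beta(A)|\,d\beta=\int_\Lambda(f_{A'}-f_A)'(\beta)\,d\beta\leq1 .$$
As $\Lambda$ has length $1/8$, the average in {\bf H2} is at most $8k+1$.

For {\bf H3} let $\sigma\supset\tau$ be a satisfying assignment and put $H=H_\beta(A)$. Let $I$ be a non-empty set of at most $\delta n/2$ clauses not satisfied by $\sigma_H$. The clauses of $I_\beta(A)$ have all their variables in $H$, so they are satisfied by $\sigma_H$ and $I$ is disjoint from $I_\beta(A)$. By maximality, $|V(I)\setminus H|>\beta|I|$. If $|I|=1$, this gives $\partial_H(I)\geq2$. If $|I|\geq2$, then
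$$\partial_H(I)\geq2|V(I)\setminus H|-k|I|>(k-5/2)|I|\geq|I|/2,$$
and so $\partial_H(I)\geq(|I|+1)/2\geq1+|I|/4$. Now apply Lemma~\ref{lem_width}.
\end{proof}

\subsection{Tracing a successful descent}
Let $\cS$ be a solver as in Theorem~\ref{thm2}, stopped after $\omega$ moves. We sum over the time of the last restart and over the positions of the final trail that were filled by voluntary backjumps. This yields a history that is empty or ends in a restart, and a set $G\subset[n]$, with the following property. Let $\cW$ be the event that the solver succeeds without a further restart and that $G$ is the set of positions of the final trail filled by voluntary backjumps. Then, conditioning from now on on that history,
\begin{equation}\label{eq_W}
\suc(\cS,\Phi,\omega)\leq(\omega+1)(e/\gamma)^{\gamma n}\,\pr[\cW].
\end{equation}

We trace the run position by position. Suppose that we have reached a trail $\tau$ of length $i-1$.
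\begin{itemize}
\item If $i\in G$, we let the solver run until it puts an inferred literal into position $i$.
\item If $i\notin G$, we let it make one move. If this is an inference, we go on. If it is a decision $l$, we call the move a {\em round}. We then go on at once if $\tau\not\vdash\neg l$. Otherwise we let the solver run until it replaces $l$ by an inferred literal.
\end{itemize}
We give up if the solver restarts, removes a literal of $\tau$, or runs out of time.

On $\cW$ we never give up, and the traced trails are the initial segments of the final trail. This follows by induction from Fact~\ref{fact}. Indeed, for $i\notin G$ a decision with $\tau\not\vdash\neg l$ could be replaced only by a voluntary backjump, so it stays. A decision with $\tau\vdash\neg l$ is not part of any satisfying assignment that extends $\tau$, so it is replaced.

For $r\leq R$ let $A_r$ be the set of variables decided in the first $r$ rounds. By {\bf H1} and {\bf H3}, on $\cW$ every trail traced before round $r+1$ has its variables in $H_\beta(A_r)$, for all $\beta\in\Lambda$. By {\bf H2} some $H_\beta(A_r)$ has size at most $9kr<n$. So on $\cW$ there are at least $R$ rounds. If the tracing ends earlier, we pad it with dummy rounds in which $A_r$ does not change.

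Let $\cX$ be the set of pairs $(l,\beta)$ of a literal and a point of $\Lambda$, and let $\nu$ be the uniform probability measure on $\cX$. Put
$$D_r=\{(l,\beta)\in\cX:\var(l)\in H_\beta(A_r)\}.$$
These sets increase, $D_r$ is known after round $r$, and by {\bf H1} and {\bf H2}
\begin{equation}\label{eq_D}
D_0=\emptyset,\qquad\nu(D_r\setminus D_{r-1})\leq9k/n\leq1/(4R).
\end{equation}

Since $\cS$ is $p$-exploring, we may generate the decision in round $r$ as follows. Independently of the past, draw a bit $\kappa_r$ with $\pr[\kappa_r=1]=p$ and, independently, a uniform point $\xi_r=(l_r,\beta_r)\in\cX$. If $\kappa_r=1$ and $l_r$ is unassigned, the decision is $l_r$. Otherwise it is drawn from the remaining part of the solver's distribution. We draw $\kappa_r,\xi_r$ in dummy rounds as well.

Call round $r$ a {\em hit} if $\kappa_r=1$ and $\xi_r\notin D_{r-1}$. In a hit we have $\var(l_r)\notin H_{\beta_r}(A_{r-1})$. On $\cW$ this means that $l_r$ is unassigned and, by {\bf H3}, that $\tau\not\vdash\neg l_r$. Consequently,
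\begin{equation}\label{eq_hit}
\text{on $\cW$, the final satisfying assignment contains the literal $l_r$ of every hit.}
\end{equation}

\subsection{Absorbing additional clauses}
Put $M=pR/4$.

\begin{lemma}\label{lem_couple}
For every integer $b\geq1$ there is $\zeta'=\zeta'(k,p,b)>0$ such that for large $n$ the above process can be coupled with $M$ independent uniformly random pairs of literals in such a way that, with probability at least $1-\exp(-\zeta'n)$, all but at most $M/b$ pairs contain the literal of a hit.
\end{lemma}
\begin{proof}
Draw $M$ independent uniform pairs of points of $\cX$, numbered $1,\ldots,M$, and keep them hidden. Their literals are the pairs in the statement. Split the $R$ rounds into $b$ consecutive blocks of equal length and put $E_i=D_{iR/b}$. By~\eqref{eq_D},
\begin{equation}\label{eq_E}
\nu(E_i)\leq\frac14,\qquad\frac{\nu(E_i\setminus E_{i-1})}{\nu(\cX\setminus E_{i-1})}\leq\frac1{3b}.
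\end{equation}

At the start of block $i$ we reveal, for every pair that has not yet been {\em called}, which of its two points lie in $E_{i-1}$. We call the pair if at least one of them does, or if its number is congruent to $i$ modulo $b$. If both points lie in $E_{i-1}$, the pair is {\em lost}. From every other pair called now we put the first point outside $E_{i-1}$ into the queue of block $i$. Given all that has been revealed, the queued points and the points of the uncalled pairs are independent and uniform on $\cX\setminus E_{i-1}$.

In each round $r$ of block $i$ we draw $\kappa_r$ and a fresh uniform point $\xi_r'\in\cX$. If $\kappa_r=1$, $\xi'_r\notin E_{i-1}$ and the queue is not empty, we remove the next point from the queue and use it as $\xi_r$. Otherwise we put $\xi_r=\xi_r'$. We have merely replaced one uniform point of $\cX\setminus E_{i-1}$ by another. So $(\kappa_r,\xi_r)$ has the correct distribution given the past, and this is a coupling.

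By~\eqref{eq_E} and the Chernoff bound, each of the following statements fails with probability at most $\exp(-\Omega(n))$, where the constant depends only on $k,p,b$.
\begin{enumerate}
\item In every block at most $2M/b$ pairs are called and at most $M/(2b^2)$ are lost. Indeed, each point of a previously uncalled pair is found in $E_{i-1}$ with conditional probability at most $1/(3b)$, independently of the others.
\item Every block $i$ has at least $pR/(2b)=2M/b$ rounds with $\kappa_r=1$ and $\xi_r'\notin E_{i-1}$. Indeed, each round qualifies with conditional probability at least $3p/4$.
\item At most $M/(2b)$ of the rounds that use a queued point fail to be hits. Indeed, there are at most $M$ such rounds, and in each the point lies in $D_{r-1}$ with conditional probability at most $1/(3b)$.
\end{enumerate}
Every pair is called at some time. By (1) and (2) every queue is emptied within its block. So by (1) and (3), at most $M/(2b)+M/(2b)$ pairs fail to supply a hit.
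\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We have $M=p\delta n/128$. Put $\eps=p\delta/256$, so that $m+M\geq(r_k+\eps)n$. Take $\eta,\zeta$ from~\eqref{eq_energy} for $r=r_k+\eps$, and choose $b$ with $M/b\leq\eta n$.

Let $\PSI$ consist of $M$ independent random $k$-clauses. For a formula $\Phi$ let $q(\Phi)$ be the probability that some assignment violates at most $\eta n$ clauses of $\Phi\wedge\PSI$. By~\eqref{eq_energy} we have $\Erw\,q(\PHI)\leq\exp(-\zeta n)$. Hence \whp\ $\PHI$ satisfies both {\bf Q1} and $q(\PHI)\leq\exp(-\zeta n/2)$.

Fix such a formula $\Phi$ and a solver $\cS$. Extend each pair from Lemma~\ref{lem_couple} by $k-2$ fresh random literals. This produces a copy of $\PSI$. If $\cW$ and the event of Lemma~\ref{lem_couple} both occur, then by~\eqref{eq_hit} the assignment found by the solver violates at most $M/b$ clauses of $\Phi\wedge\PSI$. Thus $\pr[\cW]\leq q(\Phi)+\exp(-\zeta'n)$, and~\eqref{eq_W} gives
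$$\suc(\cS,\Phi,\omega)\leq(\omega+1)(e/\gamma)^{\gamma n}\big(\exp(-\zeta n/2)+\exp(-\zeta'n)\big).$$
Since $\zeta,\zeta'$ do not depend on $\gamma$, the right side is at most $\exp(-\gamma n)$ if $\gamma$ is small enough.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec_thm3}

Take $c=1200$ and $\gamma=\gamma_0$, and put $t_0=600\,n\ln k/k$. Since $\rho\leq1$, we have $k\geq1200\ln^2k$. By Lemma~\ref{lem_Q1} we may assume {\bf Q1}. Fix $\sigma_0\in\Sigma$ and suppose that some trail is a satisfying assignment $\sigma$ whose decisions all agree with $\sigma_0$. Let $T$ be the set of variables on which $\sigma$ and $\sigma_0$ differ, and let $t=|T|$. All variables of $T$ are inferred.

First suppose that $t\leq t_0$. There are at most $(en/t_0)^{t_0}\leq k^{t_0}$ assignments within distance $t_0$ of $\sigma_0$. Each satisfies $\PHI$ with probability at most $\exp(-\rho n)\leq k^{-2t_0}$. So this case has probability at most $k^{-t_0}$.

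Now suppose that $t>t_0$. Move the literals of $\pi=\sigma\cap\sigma_0$ to the front of the trail and mark them as decisions. The result is again a trail, because $\tau\vdash l$ is preserved when further variables other than $\var(l)$ are assigned. Let $\pi'$ consist of $\pi$ and the next $\lfloor t/2\rfloor$ literals. Lemma~\ref{lem_closure} with $u=t/8$ gives a set $B$ with
$$\neg\pi\subset B,\qquad B\cap\pi=\emptyset,\qquad|B|\leq n-t/4,\qquad N(B)\geq t/32 .$$
As $T$ and $\sigma_0$ determine $\pi$, there are at most $\binom nt4^t\leq(4en/t_0)^t\leq k^t$ choices for $(T,B)$. For each of them $N(B)$ is a binomial variable, and~\eqref{eq_short} gives
$$\Erw N(B)\leq(2k)^6\,n\exp\Big(-\frac{kt}{8n}\Big)\leq(2k)^6\,n\,k^{-75}\leq k^{-68}t .$$
Hence $\pr[N(B)\geq t/32]\leq(32ek^{-68})^{t/32}\leq k^{-2t}$. Summing over $t>t_0$, we see that this case has probability at most $2k^{-t_0}$.

Finally, $3k^{-t_0}|\Sigma|=o(1)$, so a union bound over $\sigma_0$ completes the proof. \qed

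\end{document}
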